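\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=red,citecolor=green]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ha}{\mathcal H}
\newcommand{\modd}{\operatorname{mod}}
\newcommand{\capp}{\operatorname{cap}}
\newcommand{\inter}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{\textbf{THEOREM}}[section]
\newtheorem{lemma}[theorem]{\textsc{Lemma}}
\newtheorem{proposition}[theorem]{\textsc{Proposition}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{\textsc{Question}}

\begin{document}

\title[Surface moduli and parametrization]{On the insufficiency of surface moduli for quasisymmetric parametrization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
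For every $n\geq4$ we construct an Ahlfors regular, linearly locally contractible Riemannian metric on $\R^n$ in which surfaces of all dimensions satisfy the euclidean lower bounds for conformal modulus, but which is not quasisymmetric to the euclidean metric. The obstruction comes from the nonamenability of a free group.
\end{abstract}
\maketitle

\section{Introduction and the main result}

Let $\Gamma$ and $\Gamma^*$ be the families of paths joining the two pairs of opposite sides of a planar quadrilateral. Their conformal moduli satisfy
\begin{equation}\label{eq:duality}
\modd_2\Gamma\cdot\modd_2\Gamma^*=1.
\end{equation}
Estimates of this kind decide which metric surfaces have good coordinates. Rajala \cite{Raj} proved that a metric plane of locally finite area is quasiconformally equivalent to a planar domain if and only if \eqref{eq:duality} holds up to a uniform constant and points have zero capacity. Bonk and Kleiner \cite{BK} used moduli to prove that every Ahlfors $2$-regular, linearly locally contractible $2$-sphere is quasisymmetric to the round sphere. The terminology is recalled in Section \ref{sec:def}.

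In higher dimensions, regularity and contractibility are not enough. Semmes \cite{Sem1} gave a counterexample in dimension three, based on the Bing double and on a lemma of Freedman and Skora \cite{FS}. Further examples are due to Heinonen and Wu \cite{HW}, Pankka and Wu \cite{PW}, and Pankka and Vellis \cite{PV}. These proofs all rest on the same property of $\R^n$: a disk spanning a given loop can be translated, and its translates form a family of definite modulus. In the examples, such disks would have to cross too many small handlebodies.

It is therefore natural to seek a parametrization theorem in terms of moduli of surfaces. This is a stated motivation of Lohvansuu \cite{Loh}, who, following Freedman and He \cite{FH}, proved the upper bound in the analogue of \eqref{eq:duality} for homology classes of any codimension in a cube. Kangasniemi and Prywes \cite{KP} obtained an exact duality by using differential forms in place of densities. We show that, when $n\geq4$, a space can be as rich in surfaces of every dimension as $\R^n$ and still have no quasisymmetric parametrization.

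Let $Y$ be a Riemannian $n$-manifold and $1\leq k\leq n-1$. Let $P$ be a finite connected $k$-dimensional simplicial complex with its path metric. Given $\sigma\colon P\to Y$ and $\delta>0$, let $\Gamma(\sigma,\delta)$ be the family of Lipschitz maps $\tau\colon P\to Y$ with $\sup_P d(\sigma,\tau)\leq\delta$. We call $Y$ \emph{$k$-Loewner} if for every $P$ and $\delta>0$ there is $c>0$ such that
\[
\modd_{n/k}\Gamma(\sigma,\delta r)\geq c
\]
for all $r>0$ and all $r$-Lipschitz maps $\sigma\colon P\to Y$. Translations show that $\R^n$ is $k$-Loewner. The condition gives lower bounds, at every location and scale, for the moduli of paths, of spanning disks, of tori, and of the representatives of a homotopy or homology class.

We also consider embedded surfaces. Let $\Sigma_A(z,r)$ be the family of embedded Lipschitz $(n-1)$-spheres that bound a topological ball containing $B(z,r)$ and contained in $B(z,Ar)$.

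\begin{theorem}\label{thm:main}
For every $n\geq4$ there is a complete Riemannian manifold $Y$ of bounded geometry, homeomorphic to $\R^n$, with the following properties.
\begin{enumerate}[i)]
\item $Y$ is Ahlfors $n$-regular and linearly locally contractible.
\item $Y$ is $k$-Loewner for every $1\leq k\leq n-1$.
\item There are $A>1$ and $c>0$ such that $\modd_{n/(n-1)}\Sigma_A(z,r)\geq c$ for all $z\in Y$ and $r>0$.
\item There is no quasisymmetric homeomorphism $Y\to\R^n$.
\end{enumerate}
\end{theorem}

By \emph{i)} and \cite{Sem2}, $Y$ supports a Poincar\'e inequality. Quasiconformal homeomorphisms $Y\to\R^n$ would then be quasisymmetric \cite{HK}, so there are none of those either.

The obstruction also applies to the decomposition spaces of \cite{HW,PW}. Such a space $\R^3/G$ carries Semmes metrics $d_\lambda$, in which the handlebodies of the $j$th stage have size $\lambda^j$. The results of \cite{HW,PW} on the products $\R^3/G\times\R^m$, $m\geq1$, require that $\lambda$ is not too small. The following theorem has no such restriction.

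\begin{theorem}\label{thm:semmes}
For every $m\geq1$ there is a decomposition $G$ of $\R^3$, given by a self-similar sequence of genus two handlebodies, each contractible in the preceding stage, such that $(\R^3/G,d_\lambda)\times\R^m$ is not quasisymmetric to $\R^{3+m}$ for any $0<\lambda<1$.
\end{theorem}

These products are homeomorphic to $\R^{3+m}$ by a theorem of Edwards and Miller \cite{EM}. They are Ahlfors regular and linearly locally contractible when $\lambda$ is small \cite{PW}.

A parametrization by $\R^n$ provides many spheres, but it also arranges them in a nested family. We show that this nesting is impossible. Our handlebodies have lifts which are clasped to each other in the pattern of a tree. A ball which contains an essential loop of one lift must meet several neighboring lifts. As the ball grows, the number of lifts that it meets therefore tends to grow exponentially, and this is incompatible with the volume of $\R^n$. We prove both theorems in Section \ref{sec:proof}. In Section \ref{sec:cap} we express the obstruction as a failure of duality between modulus and capacity.

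Several ingredients are borrowed. The use of linking between lifts goes back to Whitehead \cite{Wh}. Forcing distortion by taking many handlebodies at each stage appears in the work of Freedman and Starbird \cite{FSt} on the Bing involution, where the estimate is obtained from small planar disks. For the modulus bounds we use an averaging argument similar to the convolution in \cite{Loh}, and White's method \cite{White} of replacing chains by disks.

\section{Definitions}\label{sec:def}

\subsection{Quasisymmetry and modulus}
A homeomorphism $f$ between metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta\colon[0,\infty)\to[0,\infty)$ such that
\[
d(z,z')\leq t\,d(z,z'')\quad\text{implies}\quad d(f(z),f(z'))\leq\eta(t)\,d(f(z),f(z'')).
\]
A space is \emph{Ahlfors $n$-regular} if $\Ha^n(B(z,r))$ is comparable to $r^n$ for all balls. It is \emph{linearly locally contractible} if every ball $B(z,r)$ contracts to a point in $B(z,Cr)$, with $C$ fixed. \emph{Bounded geometry} means that the injectivity radius is bounded below and that the curvature and its derivatives are bounded.

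Let $\tau$ be a Lipschitz map from a $k$-dimensional polyhedron to a Riemannian $n$-manifold $Y$. Its area measure $\nu_\tau$ is the image under $\tau$ of $J_\tau\,d\Ha^k$, where $J_\tau$ is the $k$-dimensional Jacobian. For a family $\Gamma$ of such maps,
\[
\modd_p\Gamma=\inf_\rho\int_Y\rho^p\,d\Ha^n,
\]
where $\rho\geq0$ ranges over the Borel functions with $\int\rho\,d\nu_\tau\geq1$ for all $\tau\in\Gamma$. Such functions are \emph{admissible}. Counting area without multiplicity, as in \cite{Loh}, can only increase the modulus. The modulus with $p=n/k$ is invariant under scaling of the metric.

\subsection{A pattern of handlebodies}\label{sub:pattern}
Let $H$ be a smooth orientable handlebody of genus two, and let $F=\pi_1(H)$. Choose a subgroup $F'\subset F$ of index three. It is free of rank four, with a basis $t_1,\dots,t_4$.

Fix also a genus two handlebody $E\subset\Sp^3$ such that $\partial E$ is $\pi_1$-injective in $\Sp^3\setminus\inter E$. Thurston's knotted Y is an example, since its exterior is hyperbolic with totally geodesic boundary \cite[Example 3.3.12]{Th}. The handlebody $E$ is a regular neighborhood of a rose with two petals.

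Place a copy of this rose in a ball $B\subset\inter H$. Choose four disjoint arcs with endpoints on $\partial B$, otherwise outside $B$, which represent $t_1,\dots,t_4$. For each arc, pull two thin fingers out of one petal. We use the first petal for $t_1,t_2$ and the second petal for $t_3,t_4$. The two fingers leave $B$ at the two ends of the arc, follow the arc to its midpoint, and hook each other there once, as in the Whitehead link. We call a thin regular neighborhood $H'$ of the resulting rose a \emph{child} of $H$. It is contractible in $H$.

The interior of the universal cover $\widetilde H$ is homeomorphic to $\R^3$, and we write $\Sp^3$ for its one-point compactification. The child has lifts $H'_a$, $a\in F$. We say that $a$ and $at_i^{\pm1}$ are \emph{neighbors}, through the first petal if $i\leq2$ and through the second petal if $i\geq3$. The construction has the following properties.
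\begin{enumerate}[(P1)]
\item Every $a$ has four neighbors through each petal. The graph of neighbors is a forest, and $F'$ is one of its components.
\item Each $H'_a$ lies in the interior of a ball $B_a$, consisting of a lift of $B$ and eight arms around the fingers. Distinct balls $B_a$ and $B_b$ are disjoint unless $a$ and $b$ are neighbors. If they are neighbors through the $i$th petal, then the rose of $H'_a$ meets $B_b$ in a single arc, which lies on the $i$th petal, and the $i$th petals of $H'_a$ and $H'_b$ have linking number $\pm1$.
\item Each $H'_a$ is isotopic in $\Sp^3$ to a copy of $E$, since its fingers can be retracted when the other lifts are ignored.
\end{enumerate}

Given $N\geq1$, perform this construction $N$ times with disjoint balls and arcs. We obtain disjoint children $H^1,\dots,H^N$. Fix diffeomorphisms $\iota_i\colon H\to H^i$. The set $S=H\setminus\bigcup_i\inter H^i$ is the \emph{shell} of $H$. By the homotopy extension property there is a smooth map
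\[
\kappa\colon H\to H
\]
which is the identity near $\partial H$, preserves $\inter H$, and is constant on each child.

\subsection{The spaces}\label{sub:spaces}
Fix $0<\lambda<1$. Choose Riemannian metrics $g_0,g_1$ on $H$ which agree near $\partial H$ and satisfy $\iota_i^*g_1=\lambda^2g_0$ for all $i$. Iterating the maps $\iota_i$ produces a tree of nested handlebodies $H_v$, each identified with $H$. Give them \emph{scales} $\ell_v$, so that the children of $H_v$ have scale $\lambda\ell_v$, and equip the shell of $H_v$ with the metric $\ell_v^2g_1$. These metrics fit together smoothly. The descendants of $H_v$ of scale $\lambda^j\ell_v$ are said to have \emph{depth} $j$ in $H_v$. We use this construction in two ways.

First, start with $(H,g_0)$, of scale $1$. Put $N$ copies of it into a shell of scale $\lambda^{-1}$, then $N$ copies of the result into a shell of scale $\lambda^{-2}$, and so on. Regard each stage as the first child of the next. The union is a complete Riemannian $3$-manifold $(W,g)$ of bounded geometry. Its handlebodies of scale $1$ are not subdivided.

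Second, embed $H$ in $\R^3$, give it scale $1$, and subdivide indefinitely. Collapse each component of the intersection of all the stages to a point. The quotient $\R^3/G$ has a length metric $d_\lambda$, given by the above metrics on the shells and by the euclidean metric outside $H$. This is the Semmes space of Theorem \ref{thm:semmes}.

Let $X$ be either of these spaces, and let $X_v\subset X$ be the set corresponding to $H_v$. Summing a geometric series gives a constant $C_0$ such that
\begin{equation}\label{eq:round}
\diam X_v\leq C_0\ell_v,\qquad \dist(X_w,X\setminus\inter X_v)\geq\ell_v/C_0
\end{equation}
whenever $H_w$ is a child of $H_v$.

On $W$ we fix a smooth positive function $\ell$ which equals $\ell_v$ times one fixed function on the shell of each $H_v$, and is constant on the handlebodies of scale $1$. After multiplying by a constant, we may assume that $\ell$ is $\frac12$-Lipschitz. The metric $\ell^{-2}g$ has bounded geometry.

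\begin{lemma}\label{lem:regular}
If $N\lambda^3<1$ and $m\geq1$, then $W\times\R^m$ is Ahlfors $(3+m)$-regular, linearly locally contractible, and homeomorphic to $\R^{3+m}$.
\end{lemma}

\begin{proof}
The volume of $H_v$ is comparable to $\ell_v^3$, since $\sum_j(N\lambda^3)^j<\infty$. For a small constant $c$, the balls $B(x,r)\subset W$ with $r\leq c\ell(x)$ lie in uniformly bi-Lipschitz euclidean charts. If $r>c\ell(x)$, then by \eqref{eq:round} the ball $B(x,r)$ lies in some $H_v$ with $\ell_v\leq Cr$, and so it contracts in the parent of $H_v$. It also contains either $B(x,c\ell(x))$ with $\ell(x)$ comparable to $r$, or a handlebody of scale comparable to $r$. Thus $W$ is regular and linearly locally contractible, and these properties pass to the product. Finally, $W$ is an increasing union of handlebodies, each contractible in the next, so $W\times\R$ is homeomorphic to $\R^4$ by McMillan's theorem \cite{McM}.
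\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Define
\[
\Theta_n=\sup_{i\geq1}\ 4\Bigl(\frac23\Bigr)^{i-1}\bigl(2i(i+1)\bigr)^{2n}<\infty.
\]
Theorem \ref{thm:semmes} and part \emph{iv)} of Theorem \ref{thm:main} follow from the next result.

\begin{theorem}\label{thm:general}
Let $n=3+m\geq4$, $N>\Theta_n$ and $0<\lambda<1$. If $X$ is either of the spaces of Subsection \ref{sub:spaces}, then $X\times\R^m$ is not quasisymmetric to $\R^n$.
\end{theorem}

For Theorem \ref{thm:main} we take $Y=W\times\R^m$ with $N>\Theta_n$. We prove \emph{ii)} and \emph{iii)} for sufficiently small $\lambda$ in Subsection \ref{sub:modulus}. Lemma \ref{lem:regular} gives the remaining claims.

A \emph{chain} is a sequence $H_0\supset H_1\supset\dots$ of handlebodies, each a child of the preceding one. The proof of Theorem \ref{thm:general} is based on the following estimate, in which no regularity of the map $\psi$ is needed.

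\begin{proposition}\label{prop:core}
Let $V$ be a manifold with a finite Borel measure $\mu$. Let $u\colon V\to[0,2)$ be continuous. Assume that the sets $V_t=\{u<t\}$ are simply connected for $1\leq t\leq2$, and that the sets $\{u\leq t\}$ are compact for $t<2$.

Let $H=H_0\supset\dots\supset H_{K+1}$ be a chain, and let $\psi\colon V\to\inter H$ be a continuous map such that $\psi(V_1)$ meets $H_{K+1}$. Then there are $1\leq s<t\leq2$ and a component $U$ of $V_t\cap\psi^{-1}(\inter H_K)$ such that
\begin{enumerate}[a)]
\item $\psi(U\cap V_s)$ meets $H_{K+1}$,
\item $\psi\colon U\to H_K$ is trivial on fundamental groups,
\item $\mu(U)\leq\Theta_n^K(t-s)^{2n}\mu(V)$.
\end{enumerate}
\end{proposition}

The proof is given in Subsection \ref{sub:top}.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Suppose that $f\colon X\times\R^m\to\R^n$ is an $\eta$-quasisymmetric homeomorphism. Let $K$ be large, and choose $H_v$ which has descendants of depth $K+1$. All constants below are independent of $K$ and $v$.

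There is a continuous map $\chi\colon X_v\to H$ under which every descendant of depth at most $K+1$, and its interior, has the corresponding subset of $X_v$ as its preimage. For $X=W$ we use the identification of $H_v$ with $H$. For $X=\R^3/G$ we follow this identification by a copy of $\kappa$ in each descendant of depth $K+1$, which makes the map well defined on the quotient.

Choose $x_0$ in a descendant of depth $K+1$. Normalize $f$ so that $f(x_0,0)=0$ and so that $V=B(0,2)$ is the largest ball about $0$ contained in $f(\inter X_v\times\R^m)$. Let $X_{v_j}$ be the descendant of depth $j$ containing $x_0$. By \eqref{eq:round},
\[
|f(x,0)|\leq2\eta(C_0^2\lambda^j)\qquad\text{for }x\in X_{v_j}.
\]
Hence there is $j_1$, independent of $K$, with $f(X_{v_{j_1}}\times\{0\})\subset B(0,1)$.

Let $\psi\colon V\to\inter H$ be the composition of $f^{-1}$, the projection to $X$, and $\chi$. Let $u(\zeta)=|\zeta|$, and let $\mu$ be Lebesgue measure. There are $N^{K-j_1}$ descendants $X_w$ of depth $K$ inside $X_{v_{j_1}}$. For each of them, apply Proposition \ref{prop:core} to the chain ending with $H_w$ and one of its children. We obtain $s$, $t$ and
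\[
U\subset V\cap f(\inter X_w\times\R^m).
\]

By \emph{a)} there is $z=(x,y)$, with $x$ in a child of $X_w$, such that $f(z)\in U$ and $|f(z)|<s$. The slice $\inter X_w\times\{y\}$ is connected and contains $z$. It also contains loops, near its boundary, whose images under $\chi$ are essential in $H_w$. By \emph{b)} its image under $f$ is not contained in $U$, and therefore not in $B(0,t)$. So the slice contains a point $z'$ with
\[
|f(z')-f(z)|\geq t-s.
\]
If $z''\notin\inter X_w\times\R^m$, then $d(z,z')\leq C_0^2d(z,z'')$ by \eqref{eq:round}. Consequently $|f(z'')-f(z)|\geq(t-s)/\eta(C_0^2)$. It follows that $U$ contains the ball about $f(z)$ of radius $(t-s)\min\{1,1/\eta(C_0^2)\}$. Thus
\begin{equation}\label{eq:thick}
\mu(U)\geq c(t-s)^n.
\end{equation}
Comparing with \emph{c)} gives $(t-s)^n\geq c\,\Theta_n^{-K}/\mu(V)$. Substituting this in \eqref{eq:thick} gives $\mu(U)\geq c^2\Theta_n^{-K}/\mu(V)$. The sets $U$ belonging to different $w$ are disjoint, so
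\begin{equation}\label{eq:final}
\mu(V)^2\geq c^2N^{K-j_1}\Theta_n^{-K}.
\end{equation}
Since $V=B(0,2)$ and $N>\Theta_n$, this is false for large $K$.
\end{proof}

\subsection{Topological lemmas}\label{sub:top}
We use a standard consequence of van Kampen's theorem. If manifolds are glued along boundary components which are $\pi_1$-injective on both sides, then each piece is $\pi_1$-injective in the union.

\begin{lemma}\label{lem:incompressible}
If $H_0\supset\dots\supset H_l$ is a chain and $l\geq1$, then $\partial H_0$ is $\pi_1$-injective in $H_0\setminus\inter H_l$.
\end{lemma}

\begin{lemma}\label{lem:inject}
Let $H\supset H'\supset\dots\supset H_l$ be a chain with $l\geq2$, and let $Z_b$ be the lift of $H_l$ contained in $H'_b$. Let $b_1$ and $b_2$ be neighbors of $a$ through the first and the second petal, respectively. Then
\[
\pi_1(H'_a)\longrightarrow\pi_1\bigl(\Sp^3\setminus(Z_{b_1}\cup Z_{b_2})\bigr)
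\]
is injective.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:incompressible}]
It suffices to show that both $\partial H$ and $\partial H'$ are $\pi_1$-injective in $H\setminus\inter H'$, for every child $H'$. A null-homotopy of a loop of $\partial H'$ lifts to a null-homotopy in $\Sp^3\setminus\inter H'_a$. So the claim for $\partial H'$ follows from (P3).

Suppose the claim fails for $\partial H$. By the loop theorem there is a properly embedded disk $D\subset H\setminus H'$ whose boundary is essential in $\partial H$. A lift $\widetilde D$ cuts $\widetilde H$ into two simply connected pieces. Neither piece is compact. Otherwise the boundary of that piece would consist of spheres, and $\partial\widetilde D$ would bound a disk in $\partial\widetilde H$.

The group $F'$ has finite index and so acts cocompactly on $\widetilde H$. Hence both pieces contain lifts $H'_a$ with $a\in F'$. By (P1) there are neighbors whose lifts lie in different pieces. Loops in different pieces bound disjoint disks and have linking number zero. This contradicts (P2).
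\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:inject}]
Put $M=\Sp^3\setminus\inter(H'_{b_1}\cup H'_{b_2})$. By (P1), $b_1$ and $b_2$ are not neighbors, so the balls $B_{b_1}$ and $B_{b_2}$ are disjoint. Therefore
\[
\pi_1(M)=G_1*G_2,\qquad G_i=\pi_1(B_{b_i}\setminus\inter H'_{b_i}).
\]
The linking number with the $i$th petal of $H'_{b_i}$ defines a homomorphism $G_i\to\Z$. By (P2), the $i$th petal of $H'_a$ represents an element of $G_i$ which is mapped to $\pm1$. So the composition $\pi_1(H'_a)\to\pi_1(M)\to\Z*\Z$ is an isomorphism, and $H'_a$ is $\pi_1$-injective in $M$.

The surface $\partial H'_{b_i}$ is $\pi_1$-injective in $M$ by (P3), and in $H'_{b_i}\setminus\inter Z_{b_i}$ by Lemma \ref{lem:incompressible}. Hence $M$ is $\pi_1$-injective in the complement of $Z_{b_1}\cup Z_{b_2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
For $j=0,\dots,K$ we construct $1\leq s<t\leq2$ and a component $U$ of $V_t\cap\psi^{-1}(\inter H_j)$ such that $\psi(U\cap V_s)$ meets $H_{K+1}$, the map $\psi\colon U\to H_j$ is trivial on fundamental groups, and
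\begin{equation}\label{eq:induction}
\mu(U)\leq\Theta_n^j(t-s)^{2n}\mu(V).
\end{equation}
For $j=0$ take $s=1$, $t=2$ and $U=V$.

Suppose that $s,t,U$ have been constructed for some $j<K$. Identify $H_j$ with $H$, and write $H'$ for $H_{j+1}$. The restriction of $\psi$ to $U$ has a lift $\widetilde\psi\colon U\to\inter\widetilde H$. Let $Z_a\subset H'_a$ be the lifts of $H_{K+1}$. For $i\geq1$ set
\[
r_i=s+\frac{t-s}2\Bigl(1-\frac1i\Bigr),\qquad
A_i=\{a\in F:\ \widetilde\psi(U\cap V_{r_i})\text{ meets }Z_a\}.
\]
The sets $A_i$ are nonempty and increase with $i$. Their union is finite. Indeed, $\{u\leq(s+t)/2\}\cap\psi^{-1}(H_{K+1})$ is a compact subset of $V_t\cap\psi^{-1}(\inter H_j)$. Its intersection with the component $U$ is also compact, and the image of this intersection under $\widetilde\psi$ meets only finitely many $Z_a$.

Let $i$ be the first index for which $\#A_{i+1}\leq\frac32\#A_i$. Then $\#A_i\geq(3/2)^{i-1}$. Call $a\in A_i$ \emph{exposed} if it has at most three neighbors in $A_{i+1}$. A finite forest has fewer edges than vertices, so fewer than half of the elements of $A_{i+1}$ have four or more neighbors in $A_{i+1}$. The number of exposed elements is thus at least
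\begin{equation}\label{eq:exposed}
\#A_i-\tfrac12\#A_{i+1}\geq\tfrac14\#A_i\geq\tfrac14\bigl(\tfrac32\bigr)^{i-1}.
\end{equation}

For each exposed $a$ choose $z_a\in U\cap V_{r_i}$ with $\widetilde\psi(z_a)\in Z_a$. Let $U_a$ be the component of $V_{r_{i+1}}\cap\psi^{-1}(\inter H_{j+1})$ containing $z_a$. By connectedness, $U_a\subset U$ and $\widetilde\psi(U_a)\subset H'_a$. In particular the sets $U_a$ are disjoint. By \eqref{eq:exposed} one of them satisfies
\[
\mu(U_a)\leq4\Bigl(\frac23\Bigr)^{i-1}\mu(U)\leq\Theta_n\Bigl(\frac{r_{i+1}-r_i}{t-s}\Bigr)^{2n}\mu(U),
\]
because $r_{i+1}-r_i=(t-s)/(2i(i+1))$. We take $r_i$, $r_{i+1}$ and this $U_a$ as the data for $j+1$. Then \eqref{eq:induction} holds, and $z_a$ gives the required point over $H_{K+1}$.

It remains to show that $\psi\colon U_a\to H_{j+1}$ is trivial on fundamental groups. A loop in $U_a$ extends to a map $\varphi$ of the closed disk into $V_{r_{i+1}}$. Let $\Omega$ be the component of $(\psi\circ\varphi)^{-1}(\inter H_j)$ which contains the boundary circle. Then $\varphi(\Omega)\subset U$, again by connectedness. Define a map from the disk to $\Sp^3$ to be $\widetilde\psi\circ\varphi$ on $\Omega$, and $\infty$ elsewhere. This map is continuous, since $\psi\circ\varphi$ tends to $\partial H_j$ at the frontier of $\Omega$ in the disk. It misses $Z_b$ for every $b\notin A_{i+1}$.

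Since $a$ is exposed and has four neighbors through each petal, it has a neighbor outside $A_{i+1}$ through each petal. Lemma \ref{lem:inject} now shows that the image of the loop is contractible in $H'_a$, as required.
\end{proof}

\subsection{Modulus estimates}\label{sub:modulus}
Let $Y=W\times\R^m$ and $n=3+m\geq4$. Fix a rose which is a spine of $H$, and meridian disks $D_1,D_2$ dual to its petals. Call a Lipschitz map of a disk into $H$ \emph{normal} if it maps finitely many disjoint subdisks diffeomorphically onto disks of the form $\iota_i(D_1)$ or $\iota_i(D_2)$, and maps the rest into the shell $S$. Every Lipschitz disk with boundary in $S$ has a normal replacement with the same boundary values. To obtain one, make the disk transverse to the spines of the children, slide the intersections along the petals to the meridian disks, and push the rest out of the children.

Fix normal replacements of $D_1$ and $D_2$, each with at most $\omega$ subdisks, where $\omega\geq1$. The number $\omega$ does not depend on $\lambda$. From now on we assume that
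\begin{equation}\label{eq:small}
\omega^2N\lambda<1.
\end{equation}
In particular Lemma \ref{lem:regular} applies.

Parts \emph{ii)} and \emph{iii)} of Theorem \ref{thm:main} are scale invariant. We therefore divide all distances, the scales $\ell_v$ and the function $\ell$ by $r$, and assume that $r=1$. No constant below depends on this rescaling. Put $h=\ell/(1+\ell)$. This function is $\frac12$-Lipschitz, and $h^{-2}g$ has bounded geometry, with uniform bounds. For a Lipschitz map $\tau$ of a compact polyhedron into $Y$, define
\[
\beta_\tau(x)=h(x)^{-3}\,\nu_\tau\bigl(B(x,h(x))\times\R^m\bigr),\qquad x\in W.
\]
The next lemma reduces the modulus bounds to the construction of a single surface.

\begin{lemma}\label{lem:average}
Let $1<p<\infty$, $q=p/(p-1)$ and $\varepsilon>0$. Suppose that the image of $\tau$ has diameter at most $L$ and that $\int_W\beta_\tau^q\,d\Ha^3\leq L$. Consider the family of maps $\Psi\circ\tau$, where $\Psi$ is a diffeomorphism of $Y$ which moves points by at most $\varepsilon$. Its $p$-modulus is at least a positive constant $c(p,\varepsilon,L)$.
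\end{lemma}

\begin{proof}
We first construct a random diffeomorphism $\Phi$ of $(W,h^{-2}g)$. Cover this manifold by coordinate balls of a small fixed radius, such that the concentric balls of three times the radius split into a bounded number of disjoint families. In each tripled ball take a diffeomorphism with compact support which is a translation on the doubled ball. Choose the translation vectors independently and uniformly from a sufficiently small ball. Let $\Phi$ be the composition of these maps, taken one family at a time.

The map $\Phi$ is uniformly bi-Lipschitz and has small displacement. For every $x$, the distribution of $\Phi(x)$ has bounded density. Indeed, $x$ lies in one of the covering balls, and the earlier families keep it in the doubled ball. The translation in that ball gives it a bounded density, and the later families are bi-Lipschitz.

Let $\Psi$ be the product of $\Phi$ with an independent, uniformly distributed small translation of $\R^m$. We may arrange that $\Psi$ moves points of $Y$ by at most $\varepsilon$ and that $\Phi(x)\in B(x,h(x)/4)$. Then $\Psi$ is uniformly Lipschitz on $Y$, and for Borel functions $\rho\geq0$,
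\[
\mathbb E\,\rho(\Psi(x,y))\leq Ch(x)^{-3}\int_{B(x,h(x)/4)\times B(y,1)}\rho\,d\Ha^n.
\]
If $x'\in B(x,h(x)/4)$, then $h(x')$ is comparable to $h(x)$ and $x\in B(x',h(x'))$. Let $(x_0,y_0)$ be a point in the image of $\tau$. For admissible $\rho$, the theorem of Fubini and H\"older's inequality give
\[
1\leq\mathbb E\int\rho\,d\nu_{\Psi\circ\tau}
\leq C\int_{W\times B(y_0,L+1)}\rho(x,y)\beta_\tau(x)\,d\Ha^n\leq C\|\rho\|_p. \qedhere
\]
\end{proof}

Two kinds of $k$-dimensional pieces make a bounded contribution to $\beta_\tau$. The first kind has bounded area and lies over a set $\{h\geq c\}$. The second kind is contained in a product $W\times Q$, where $Q\subset\R^m$ is a $(k-3)$-dimensional polyhedron of bounded measure, and covers it with bounded multiplicity. Here we use that $B(x,h(x))$ has volume at most $Ch(x)^3$. We call both kinds of pieces \emph{harmless}. If the image of $\tau$ has bounded diameter, then $\beta_\tau$ is supported in a set of bounded volume.

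The following lemma is the observation behind \cite{White}.

\begin{lemma}\label{lem:white}
Let $T$ be a simply connected simplicial complex and $k\geq3$. Let $\tau$ be a simplicial map of a $k$-disk into $T$. Suppose that the chain of $\tau$ differs from a simplicial chain $z$ by a boundary. Then the boundary values of $\tau$ extend to a piecewise linear map of the disk into $T^{(k-1)}\cup|z|$, where $|z|$ is the support of $z$.
\end{lemma}

\begin{proof}
The skeleton $T^{(k-1)}$ is simply connected. By the relative Hurewicz theorem, $\pi_k(T^{(k)},T^{(k-1)})$ is the group of simplicial $k$-chains. The boundary map from this group to $\pi_{k-1}(T^{(k-1)})$ vanishes on the boundaries of $(k+1)$-simplices, since these are represented by spheres. So $\tau$ and $z$ have the same image in $\pi_{k-1}(T^{(k-1)})$. The image of $z$ is trivial in $T^{(k-1)}\cup|z|$. This gives an extension, which can be made piecewise linear relative to the boundary.
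\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part ii)]
Fix $P$ and $0<\delta<1$, and let $\sigma=(\sigma_1,\sigma_2)\colon P\to W\times\R^m$ be $1$-Lipschitz. Constants may depend on $P$ and $\delta$, but not on $\sigma$. By Lemma \ref{lem:average}, it suffices to find a Lipschitz map $\tau$ whose distance from $\sigma$ is at most an absolute constant times $\delta$, and for which $\int\beta_\tau^q$ is bounded, where $q=n/(n-k)$.

If $\ell$ is bounded below on $\sigma_1(P)$ by a fixed constant, then $\tau=\sigma$ is harmless. We may thus assume that $\sigma_1(P)\subset H_v$, with $\ell_v$ comparable to $1$. Fix a bounded $j$ such that the descendants of depth $j-1$ have diameter at most $\delta$. We may assume that $H_v$ has descendants of depth $j+3$, since otherwise $\ell$ is bounded below on all of $W$. Identify $H_v$ with $H$. Outside the descendants of depth $j+3$, the metric $g$ is uniformly comparable to $g_0$, and $h$ is bounded below.

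\emph{Reduction to product cells.} Fix a smooth triangulation of $H$ in which the descendants of depth $j-1$ and $j$ are subcomplexes. Take it so fine that the simplices outside the descendants of depth $j$ have $g$-diameter at most $\delta$. Then all simplices have $g$-diameter at most $\delta$. By general position and an isotopy supported in the descendants of depth $j$, we may assume that the $1$-skeleton misses the descendants of depth $j+1$. Fix also a periodic triangulation of $\R^m$ with mesh at most $\delta$, and translate so that $0\in\sigma_2(P)$.

Follow $\sigma_1$ by a copy of $\kappa$ in each descendant of depth $j$. This moves it by at most $\delta$ and makes it uniformly Lipschitz as a map into $(H,g_0)$. Hence there is a subdivision of $P$, independent of $\sigma$ and of mesh at most $\delta$, on which this map and $\sigma_2$ have simplicial approximations $\tau_1$ and $\tau_2$. There are only finitely many possibilities for $(\tau_1,\tau_2)$.

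Order the vertices of the subdivision, and give each simplex the coordinates $0\leq u_1\leq\dots\leq u_i\leq1$. Define maps $d_1,d_2\colon P\to P$ by applying the functions $\min\{2u,1\}$ and $\max\{2u-1,0\}$ to every coordinate. These maps preserve each simplex, and $(d_1,d_2)$ is the usual approximation of the diagonal. Put
\[
\tau=(\tau_1\circ d_1,\ \tau_2\circ d_2).
\]
The distance from $\tau$ to $\sigma$ is at most an absolute constant times $\delta$. The hyperplanes $u_l=\frac12$ divide $P$ into cells. On each $k$-cell, $\tau$ either has zero Jacobian or is an affine isomorphism onto a product $e\times Q$ of a simplex of $H$ and a simplex of $\R^m$.

Such a product is harmless if $\dim e\leq1$, if $\dim e=3$, or if $e$ is not contained in a descendant of depth $j$. This settles the case $k=1$. In the remaining cells, $e$ is a triangle in a descendant $H_w$ of depth $j$, and $\partial e$ lies in the shell of $H_w$. We change $\tau$ on these cells, keeping its boundary values. The choices depend only on the finitely many possible pairs $(e,Q)$.

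\emph{The case $k=2$.} Here $Q$ is a point. Replace $e$ by a normal disk in $H_w$. Replace each of its meridian subdisks by the fixed normal replacement of $D_1$ or $D_2$ in the corresponding child, and continue until the undivided handlebodies of $W$ are reached. At depth $i$ in $H_w$, the resulting disk has at most $C\omega^i$ pieces, each of area at most $C\lambda^{2i}$. On the shells of this depth, $h$ is comparable to $\lambda^i$. So the contribution to $\beta_\tau$ is at most $C(\omega/\lambda)^i$ there, and these shells have total volume at most $C(N\lambda^3)^i$. Since $q=n/(n-2)\leq2$,
\[
\int_W\beta_\tau^q\,d\Ha^3\leq C+C\sum_{i\geq0}\Bigl(\frac\omega\lambda\Bigr)^{2i}(N\lambda^3)^i
=C+C\sum_{i\geq0}(\omega^2N\lambda)^i,
\]
which is finite by \eqref{eq:small}.

\emph{The case $k\geq3$.} The children of $H$ are contractible in $H$, so $D_1$ and $D_2$ have zero intersection number with every loop in a child. Hence $\partial D_1$ and $\partial D_2$ are null-homologous in $S$. Applying this to the subdisks of a normal replacement of $e$, we find a $2$-chain $e'$ in $H_w$, with $\partial e'=\partial e$, which avoids the interiors of the descendants of depth $j+2$. As $H_2(H_w)=0$, there is a $3$-chain $b$ in $H_w$ with $\partial b=e-e'$. Put
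\[
z=e'\times Q+b\times\partial Q.
\]
Then $e\times Q-z=\partial(b\times Q)$, and both terms of $z$ are harmless.

Let $H_{w'}$ be the parent of $H_w$. Triangulate $H_{w'}\times Q$ so that all these chains are simplicial. Since $H_w$ is contractible in $H_{w'}$, the chains lift to $\widetilde H_{w'}\times Q$. Apply Lemma \ref{lem:white} there, and project back. The new map of the cell has its image in $H_{w'}\times Q$, a set of diameter at most $2\delta$. Its area measure is carried by $|z|$, since the $(k-1)$-skeleton has zero area. Its multiplicity is bounded, since it is one of finitely many fixed piecewise linear maps. Thus the modified map $\tau$ consists of harmless pieces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part iii)]
Let $z=(x,0)$ and $r=1$. By Lemma \ref{lem:average}, it suffices to find a sphere which bounds a ball of bounded diameter containing $B(z,2)$, and for which $\beta_\tau$ is bounded. If $\ell(x)$ is sufficiently large, a coordinate sphere will do.

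Otherwise $B(x,2)\subset H_w$, with $\ell_w$ comparable to $1$. Let $H_v$ be the parent of $H_w$. The set $M=H_w\times[-2,2]^m$ is a regular neighborhood of a rose which is contractible in $\inter H_v\times(-3,3)^m$. This manifold has dimension at least four, so by general position the rose is ambient isotopic in it to a planar rose in a coordinate ball. By uniqueness of regular neighborhoods, there are two disjoint disks attached to $\partial M$, inside $\inter H_v\times(-3,3)^m$, such that $M$ together with thin $2$-handles along these disks is a ball. This holds however thin the handles are.

The boundary of this ball consists of a part of $\partial M$ and two tubes, each the product of a disk and a small $(n-3)$-sphere. The sets $\partial H_w\times[-2,2]^m$ and $H_w\times\partial[-2,2]^m$ are harmless. Since $n-3\geq1$, the area of the tubes tends to zero with their width. We choose the width so that this area is at most $\inf_Wh^3$, which is positive. The tubes then contribute at most $1$ to $\beta_\tau$.
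\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Capacity and related open problems}\label{sec:cap}

In the plane, \eqref{eq:duality} is realized by a harmonic function, whose level curves form an extremal family. The corresponding object for the family $\Sigma_A(z,r)$ would be a function whose level sets are spheres. We impose only a weak form of this requirement. Define
\[
\capp_A(z,r)=\inf_u\int_Y|\nabla u|^n\,d\Ha^n,
\]
where $u\colon Y\to[0,2]$ ranges over the Lipschitz functions such that $u=0$ on $B(z,r)$, $u=2$ outside $B(z,Ar)$, and, for $0<t\leq2$, the set $\{u<t\}$ is simply connected and has connected complement.

In $\R^n$ this capacity is a finite constant. Without the topological requirement it would also be bounded in $Y$, by Ahlfors regularity. The natural analogue of the upper bound in \cite{Loh} is
\begin{equation}\label{eq:upper}
\bigl(\modd_{n/(n-1)}\Sigma_A(z,r)\bigr)^{(n-1)/n}\bigl(\capp_A(z,r)\bigr)^{1/n}\leq C.
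\end{equation}

\begin{proposition}
In the manifold $Y$ constructed for Theorem \ref{thm:main}, we have $\sup_{z,r}\capp_A(z,r)=\infty$ for every $A>1$. In particular, for large $A$ there is no constant $C$ for which \eqref{eq:upper} holds.
\end{proposition}

\begin{proof}
Choose $H_v$ and $x_0$ as in the proof of Theorem \ref{thm:general}, and put $z=(x_0,0)$ and $r=\ell_v/(C_0A)$. Let $u$ be a competitor for $\capp_A(z,r)$, let $V=\{u<2\}$, and let $d\mu=|\nabla u|^n\,d\Ha^n$. Then $V\subset\inter H_v\times\R^m$, and $V_1$ contains $H_{v_{j_1}}\times\{0\}$ for some $j_1$ independent of $K$. Apply Proposition \ref{prop:core} as before, with $\psi$ the projection to $H_v$. It suffices to verify \eqref{eq:thick} for large $K$, since \eqref{eq:final} then follows and shows that $\mu(V)$ is large.

On $\inter H_w\times\R^m$, let $\tilde u$ equal $u$ on $U$ and $t$ elsewhere. This function is locally Lipschitz, and $\int|\nabla\tilde u|^n=\mu(U)$. Let $z_1=(x_1,y_1)\in U\cap V_s$ be the point given by \emph{a)}. Let $M$ be the product of $\{y_1\}$ with $H_w$ minus a fixed thin collar of its boundary. By \emph{b)}, $M$ contains a point $z_2$ with $u(z_2)\geq t$. The sets $V_s$ and $\{u\geq t\}$ are connected and have diameter much larger than $\ell_w$. So for a small constant $\varepsilon$ there are continua of diameter comparable to $\varepsilon\ell_w$ through $z_1$ and $z_2$, on which $\tilde u\leq s$ and $\tilde u=t$, respectively.

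Join $z_1$ to $z_2$ by a bounded number of overlapping balls of radius $\varepsilon\ell_w$ centered on $M$. The space $Y$ supports a Poincar\'e inequality by \cite{Sem2}, so \cite[Theorem 5.9]{HK} applies. It states that if $\tilde u\leq a$ and $\tilde u\geq b>a$ on two compact subsets of a ball, both with one-dimensional Hausdorff content comparable to its radius, then $\int|\nabla\tilde u|^n\geq c(b-a)^n$ on a fixed dilate of the ball. For small $\varepsilon$ these dilates lie in $\inter H_w\times\R^m$.

Apply this to the two continua and to the subsets of each ball where $\tilde u$ is at most, or at least, its median. The medians on consecutive balls differ by at most $C\mu(U)^{1/n}$. The first median is at most $s+C\mu(U)^{1/n}$, and the last is at least $t-C\mu(U)^{1/n}$. Hence $t-s\leq C\mu(U)^{1/n}$, which is \eqref{eq:thick}.
\end{proof}

Thus $Y$ contains a thick family of separating spheres around every ball, but the spheres cannot be nested at bounded cost. This suggests that a parametrization theorem in higher dimensions should assume bounds for capacities of this type.

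\begin{question}
Let $n\geq5$, and let $Y$ be a complete, Ahlfors $n$-regular, linearly locally contractible Riemannian manifold homeomorphic to $\R^n$. Suppose that $Y$ is $k$-Loewner for all $k$, and that $\capp_A(z,r)$ is uniformly bounded for some $A$. Is $Y$ quasisymmetric to $\R^n$?
\end{question}

The genus of the handlebodies enters our proof through \eqref{eq:exposed}: a definite fraction of any finite set of lifts lies near its boundary. For the Whitehead link in a solid torus, the lifts form a line and no such estimate holds. The cyclic fundamental group of the torus is also what permits the screw motion used by Andrews and Rubin \cite{AR} to shrink toroidal decompositions in $\R^4$.

Our proof needs a large number of children, depending on the dimension. It therefore leaves the following questions open.

\begin{question}
Is the product of Bing's dogbone space with $\R$ quasisymmetric to $\R^4$ when $\lambda$ is small? Is there a single decomposition for which Theorem \ref{thm:semmes} holds for all $m\geq1$?
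\end{question}

\end{document}
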